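\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{An asymptotic law for sums-of-squares formulas over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r*_Fs$ be the least number of squares of bilinear forms over $F$ needed to write the product of a sum of $r$ squares and a sum of $s$ squares. For $s\geq 2^r$ we give an asymptotic formula for $r*_Fs-s$, with a sharp constant, over every field of characteristic not $2$ in which $-1$ is a sum of squares. The answer is the same over $\C$ as in every odd characteristic. We also prove that it is different over $\R$.
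\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of characteristic not $2$. Hurwitz's problem is to find the triples $[r,s,n]$ for which there is an identity
\[
(x_1^2+\cdots+x_r^2)(y_1^2+\cdots+y_s^2)=z_1^2+\cdots+z_n^2
\]
with each $z_i$ bilinear over $F$ in $x$ and $y$. Such an identity is a \textbf{formula of type $[r,s,n]$}, and the least possible $n$ is written $r*_Fs$.

The Hurwitz--Radon theorem says that $r*_Fs=s$ exactly when $s$ is divisible by a certain power of two, $\delta(r)$. Throughout the paper $m=\lfloor (r-1)/2\rfloor$, so that $\delta(r)$ is $2^m$ or $2^{m+1}$. For any other $s$, let $N$ be the next multiple of $\delta(r)$. Then
\[
s< r*_Fs\leq N,
\]
and we want to know where in this interval $r*_Fs$ lies. Define $\kappa\in[0,\frac12)$ by
\[
N-s=\delta(r)^{H(\kappa)},\qquad H(\kappa)=-\kappa\log_2\kappa-(1-\kappa)\log_2(1-\kappa).
\]
Call a sequence of pairs $(r,s)$ with $r\to\infty$ \textbf{regular} if $N-s$ and $\delta(r)/(N-s)$ both grow faster than every power of $r$.

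\begin{thm}\label{th:main}
Fix a field $F$ of characteristic not $2$ in which $-1$ is a sum of squares. As $r\to\infty$,
\[
r*_Fs=s+\left(\frac{(1-2\kappa)^2}{\kappa^2+(1-\kappa)^2}+o(1)\right)(N-s),
\]
uniformly for all $s\geq 2^r$ not divisible by $\delta(r)$. Along regular sequences of such pairs, $n=r*_Fs$ satisfies the sharper relation
\[
\frac{n-s}{N-n}\sim\frac{(1-2\kappa)^2}{2\kappa(1-\kappa)}.
\]
\end{thm}

This covers $\C$ and all fields of odd characteristic, including the finite ones. The remaining fields are the formally real ones, and they behave differently.

\begin{thm}\label{th:real}
Let $F$ be formally real. Along regular sequences with $s\geq 2^r$, the number $n=r*_Fs$ satisfies
\[
(1-o(1))\frac{(1-2\kappa)^2}{\kappa(1-\kappa)}\leq\frac{n-s}{N-n}\leq(1+o(1))\frac{1-2\kappa}{\kappa}.
\]
\end{thm}

For example, suppose $\kappa\to\frac14$. Then $r*_Fs$ lies asymptotically $\frac25$ of the way from $s$ to $N$ over $\C$ or $\mathbb F_p$, and at least $\frac47$ of the way over $\R$.

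Here is some background; the standard reference is \cite{S}. Dugger and Isaksen \cite{DI1} proved that the Hopf condition on binomial coefficients holds in odd characteristic. Further topological obstructions were carried over in \cite{DI2,DI3,X}. All of these are vacuous once $n-s\geq r-1$, whereas the differences $n-s$ above are exponential in $r$ for fixed $\kappa$. Formulas with very small $n-s$ were studied in \cite{A,LY}, and integer formulas near the Hurwitz--Radon range were constructed in \cite{LMO,HHZ}. At the other extreme $r=s$, there are subquadratic upper bounds over $\C$ \cite{Hr,G}.

Behind much of this work is Shapiro's conjecture that $r*_Fs$ is independent of $F$ \cite[Conj.~14.22]{S}. Zhang and Zhu \cite{ZZ} disproved it with a formula of type $[12,12,18]$ that exists over $\C$ and not over $\R$. Lynn \cite{Ly} showed that, for a fixed triple, algebraically closed fields of large enough characteristic behave like $\C$. Theorem~\ref{th:main} proves an asymptotic form of the conjecture for all fields that are not formally real, and Theorem~\ref{th:real} shows that this restriction cannot be dropped. We do not decide whether $r*_Fs$ is \emph{exactly} the same for all algebraically closed fields. Also, the two real bounds agree asymptotically only when $\kappa\to0$.

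Our lower bounds come from the following necessary condition, in which $s$ is not required to exceed $2^r$.

\begin{thm}\label{th:cond}
There is an absolute constant $C$ with the following property. Suppose a formula of type $[r,s,n]$ exists over a field $F$ of characteristic not $2$. Let $N\geq n$ be a multiple of $\delta(r)$, and let $k$ be an integer with $1\leq k<m/2$ and $\binom mk\geq Cr^9(N-s)$. Then
\[
n-s\geq\frac{(m-2k)^2}{2k(m-k)}\,(N-n).
\]
If $F$ is formally real, the right side may be doubled.
\end{thm}

The idea is as follows. A formula as in Theorem~\ref{th:cond} agrees, up to errors of small rank, with multiplication in a Clifford module. Such a module is a linear version of a union of $m$-dimensional cubes. By Harper's theorem its small subspaces grow, when multiplied by the generators, by a factor of at least $\lambda=(m-k)/k$. The formula can differ from the module in two dual ways: part of the module may be missing, and part may be collapsed to zero. A linear form of Pl\"unnecke's inequality controls both, and gives $N-s\geq\frac12(\lambda+\lambda^{-1})(N-n)$. To attain this bound we remove Hamming balls centered on a conic of pure spinors. That construction needs isotropic vectors, so it is unavailable over $\R$.

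\subsection{Organization}
Section~\ref{se:basic} deduces Theorem~\ref{th:cond} from three facts of linear algebra. Two of them are proved in Section~\ref{se:exp}, and the third in the appendix. Section~\ref{se:con} constructs the matching formulas. Section~\ref{se:comp} contains the estimates that finish the proofs of Theorems~\ref{th:main} and~\ref{th:real}.

\section{The basic argument}\label{se:basic}

Vector spaces are finite-dimensional, and $|P|$ denotes the dimension of $P$. On the subspaces of a vector space we use the metric $\dist(P,Q)=|P+Q|-|P\cap Q|$. In this section and in the appendix, all implied constants are absolute.

To prove the first assertion of Theorem~\ref{th:cond} we may take $F$ algebraically closed. We use only $2m+1$ of the $x$ variables. Let $V$ have orthonormal basis $e_0,\ldots,e_{2m}$.

\begin{defn}
A \textbf{chain} $P$ consists of vector spaces $P_0,P_1,P_2$, bilinear maps $V\times P_i\to P_{i+1}$ for $i=0,1$, and a linear map $h\colon P_0\to P_2$ such that
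\[
v(wx)+w(vx)=2\langle v,w\rangle hx\qquad(v,w\in V,\ x\in P_0).
\]
\end{defn}

Chains have subchains, quotients, and duals $P^*=(P_2^*,P_1^*,P_0^*)$. A subspace $T\subseteq P_0$ generates the subchain $(T,VT,V^2T)$. The distance between two subchains is the sum of the distances in the three degrees.

There are two main examples. A formula gives matrices $A_v\colon Y=F^s\to Z=F^n$, linear in $v$, with $A_v^{\mathsf T}A_v=\langle v,v\rangle$. The maps $A_v$ and $A_v^{\mathsf T}$ make $X=(Y,Z,Y)$ a self-dual chain with $h=1$.

Next, a \textbf{Clifford module} is a space $M$ with anticommuting operators $f_1,\ldots,f_{2m}$ of square $-1$. Its dimension is a multiple of $2^m$. We also write $M$ for the chain $(M,M,M)$ in which $v$ acts first by $v_0+\sum v_if_i$ and then by $v_0-\sum v_if_i$. Again $h=1$, and the dual is a chain of the same kind.

These are the three facts that we need.

\begin{prop}\label{pr:stable}
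Let $f_1,\ldots,f_{2m}$ be operators on $Y$ with $\rk(f_if_j+f_jf_i+2\delta_{ij})\leq d$ for all $i,j$. Then there are a Clifford module $M$ and a linear map $\phi\colon Y\to M$ such that the kernel and cokernel of $\phi$, and the image of each $\phi f_i-f_i\phi$, have dimension $O(m^3d)$.
\end{prop}

\begin{prop}\label{pr:expand}
Let $1\leq k<m/2$. If $B$ is a subspace of a Clifford module and $|B|\leq\binom m{k-1}$, then $|VB|\geq\frac{m-k+1}{k}|B|$.
\end{prop}

\begin{lemma}\label{le:pl}
Let $P$ be a chain and $T\subseteq P_0$. Put $T_i=\{x\in T: e_ix\in\sum_{j<i}e_jT\}$ for $0\leq i\leq 2m$. Then
\[
|VT|=\sum_i|T/T_i|,\qquad |V^2T|\leq\sum_i|VT/VT_i|.
\]
In particular, if $T$ minimizes $\tau=|VT|/|T|$ among the nonzero subspaces of $P_0$, then $|V^2T|\leq\tau|VT|$.
\end{lemma}

\subsection{Comparison with a Clifford module}
Assume the hypotheses of Theorem~\ref{th:cond}, and put
\[
a=N-s,\quad b=N-n,\quad t=\frac k{m-k},\quad t_1=\frac k{m-k+1},\quad L=\binom m{k-1}.
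\]
Then $0\leq b\leq a$, and we may assume $a\geq1$. Note that
\[
1-t_1\geq 1/m,\qquad t-t_1\geq1/m^2,\qquad L\geq Cr^8a.
\]
By taking $C$ large, we can make any quantity that is $O(r^8a)$ a small fraction of $L$. Our goal is the inequality $2a\geq(t+t^{-1})b$.

Write $A_i=A_{e_i}$ and $\pi=1-A_0A_0^{\mathsf T}$, so that $\rk\pi=a-b$. For $i\geq1$ the operators $f_i=A_0^{\mathsf T}A_i=-A_i^{\mathsf T}A_0$ satisfy
\[
f_if_j+f_jf_i+2\delta_{ij}=A_i^{\mathsf T}\pi A_j+A_j^{\mathsf T}\pi A_i.
\]
Proposition~\ref{pr:stable} gives $\phi\colon Y\to M$ with errors $O(r^3a)$. The numbers $|M|$ and $N$ are multiples of $2^m$ that differ by less than $2^m$. Hence $|M|=N$.

Since $A_i^{\mathsf T}=-f_iA_0^{\mathsf T}+A_i^{\mathsf T}\pi$, the three maps $\phi$, $\phi A_0^{\mathsf T}$, $\phi$ from the terms of $X$ to $M$ commute with each $e_i$ up to rank $O(r^3a)$. Let $\Delta\subseteq X\oplus M$ be the subchain generated by their graphs. It contains each graph with codimension $O(r^5a)$.

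For any subchain $\Gamma\subseteq X\oplus M$, write
\[
\gamma_i=|\Gamma_i|-N,\qquad\theta(\Gamma)=\gamma_2-\gamma_0.
\]
Its annihilator $\Gamma^\circ$ is a subchain of $X^*\oplus M^*$, with
\begin{equation}\label{eq:dual}
(\gamma_0^\circ,\gamma_1^\circ,\gamma_2^\circ)=(-a-\gamma_2,\,-b-\gamma_1,\,-a-\gamma_0).
\end{equation}
Taking annihilators preserves $\theta$ and distances.

Until we reach the real case, we use only that $\theta(\Delta)$, $|\Delta_2\cap M|$ and $|\operatorname{coker}(\Delta_0\to M)|$ are $O(r^5a)$. Passing to $\Delta^\circ$ exchanges the last two numbers. So everything below applies to annihilators as well.

Let $\cL$ be the set of subchains within distance $L/2$ of $\Delta$. Call $\Gamma\in\cL$ \textbf{minimal} if it minimizes $\theta$ on $\cL$.

\begin{lemma}\label{le:size}
Let $\Gamma\in\cL$.
\begin{enumerate}[(a)]
\item $\gamma_1\geq\tau\gamma_0$ for all $\tau\in[t_1,1]$.
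\item $-m\theta(\Gamma)\leq\gamma_i\leq m\theta(\Gamma)$ for each $i$.
\item If $\Gamma$ is minimal, then $\dist(\Gamma,\Delta)$ and the $\gamma_i$ are $O(r^6a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K\subseteq X$ and $Q$ be the kernel and cokernel of $\Gamma\to M$, so that $\gamma_i=|K_i|-|Q_i|$. Since $e_0$ and $h$ are injective on $X_0$, we have $|K_i|\geq|K_0|$. Since $e_0$ is the identity on $M$, we have $|Q_2|\leq|Q_1|\leq|Q_0|\leq L$. Proposition~\ref{pr:expand}, applied to $Q_1^*\subseteq M^*$, gives $|Q_1|\leq t_1|Q_0|$. Hence $\gamma_i\geq\tau\gamma_0$ for $i=1,2$ and $\tau\in[t_1,1]$. This includes (a).

It also shows that $\theta(\Gamma)\geq0$ and $\theta(\Gamma)\geq-(1-t_1)\gamma_0$. Therefore $\gamma_i\geq\gamma_0\geq-m\theta(\Gamma)$. The same bound for $\Gamma^\circ$, together with \eqref{eq:dual}, gives the other half of (b).

If $\Gamma$ is minimal, then $\Gamma\cap\Delta$ and $\Gamma+\Delta$ lie in $\cL$, and their values of $\theta$ add up to at most $2\theta(\Delta)$. Applying (b) to both gives $\dist(\Gamma,\Delta)\leq6m\theta(\Delta)$. This and (b) prove (c).
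\end{proof}

The next two results are the heart of the proof.

\begin{lemma}\label{le:middle}
Let $P$ be a chain. Suppose that $|VT|\geq t|T|$ for all $T\subseteq P_0$, and that $|Q_2|\leq|Q_0|$ for every quotient chain $Q$ of $P$. Then $|P_0|+|P_2|\leq(t+t^{-1})|P_1|$.
\end{lemma}

\begin{proof}
If $|P_0|\leq|P_1|$, the claim follows from $|P_2|\leq|P_0|$. Otherwise choose $T\neq0$ minimizing $\tau=|VT|/|T|$, so that $t\leq\tau<1$. By Lemma~\ref{le:pl},
\[
|T|+|V^2T|\leq(\tau^{-1}+\tau)|VT|\leq(t^{-1}+t)|VT|.
\]
The quotient of $P$ by $(T,VT,V^2T)$ satisfies the hypotheses again, the first by the choice of $T$. The result follows by induction on $|P_0|$.
\end{proof}

\begin{prop}\label{pr:key}
If $\Gamma$ is minimal, then $\gamma_0+\gamma_2\leq(t+t^{-1})\gamma_1$.
\end{prop}

\begin{proof}
Among subspaces $T\subseteq\Gamma_0$ of codimension at most $L/20$, choose one minimizing $|VT|-t|T|$. Let $\Gamma'=(T,VT,V^2T)$. Each of its terms has dimension at least $|T|$. By Lemma~\ref{le:size}(c), every subchain between $\Gamma'$ and $\Gamma$ therefore lies in $\cL$.

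Lemma~\ref{le:size}(a) and the choice of $T$ give
\[
-(t-t_1)\gamma_0'\leq\gamma_1'-t\gamma_0'\leq\gamma_1-t\gamma_0=O(r^6a).
\]
So $|\Gamma_0/T|$ and $|VT|-|T|$ are $O(r^8a)$.

Now apply Lemma~\ref{le:pl}. Here $T_0=0$, so $\sum_{i\geq1}|T/T_i|=|VT|-|T|$. In particular each $T_i$ with $i\geq1$ has codimension at most $L/20$ in $\Gamma_0$. The choice of $T$ gives $|VT/VT_i|\leq t|T/T_i|$ for these $i$. Summing, we obtain
\[
\gamma_2'-\gamma_1'\leq t(\gamma_1'-\gamma_0').
\]
Using Lemma~\ref{le:size}(a) once more,
\[
\gamma_0'+\gamma_2'-(t+t^{-1})\gamma_1'\leq(1-t)(\gamma_0'-t^{-1}\gamma_1')\leq0.
\]

Finally, $\Gamma/\Gamma'$ satisfies the first hypothesis of Lemma~\ref{le:middle} by the choice of $T$, and the second because $\Gamma$ is minimal. Add the conclusion of that lemma to the last inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cond} for arbitrary $F$]
Let $\Gamma$ be minimal. Apply Proposition~\ref{pr:key} to $\Gamma$ and to $\Gamma^\circ$, and add the results. By \eqref{eq:dual} we get $2a\geq(t+t^{-1})b$. This is the claim, since
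\[
t+t^{-1}-2=\frac{(m-2k)^2}{k(m-k)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cond} for formally real $F$]
By passing to a real closure and using Tarski's principle, we may assume that the $A_i$ are real matrices. Carry out the argument above over $\C$, and give $Y$ and $Z$ their standard Hermitian inner products. The $f_i$ are skew-adjoint on $Y$.

We first find an inner product on $M$ for which the $f_i$ are skew-adjoint and $\phi$ is an isometry up to rank $O(r^4a)$. Start with any inner product making the $f_i$ unitary. Choose $\psi\colon M\to Y$ inverse to $\phi$ up to rank $O(r^3a)$. Then $R=\psi^*\psi$ commutes with every product of distinct $f_i$ up to rank $O(r^4a)$. By Lemma~\ref{le:inv} with $\epsilon=0$, its graph is within $O(r^4a)$ of a submodule of $M\oplus M$.

A Clifford module of dimension less than $2^m$ is zero. So this submodule projects isomorphically to the first factor, and is the graph of a module map $R'$ with $\rk(R-R')=O(r^4a)$. For the same reason $R'-R'^*=0$, and $R'$ has no eigenvalue $\leq0$. The inner product $\langle R'x,y\rangle$ is the one we want.

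Give each term of $X\oplus M$ the Hermitian form $\langle\,,\rangle_X-\langle\,,\rangle_M$. For a subchain $\Gamma$, the orthogonal complements form a subchain $\Gamma^\perp=(\Gamma_2^\perp,\Gamma_1^\perp,\Gamma_0^\perp)$, with dimensions given by \eqref{eq:dual}. The form has rank $O(r^4a)$ on each of the three graphs generating $\Delta$. Hence $\dist(\Delta,\Delta^\perp)=O(r^5a)$.

If $\Gamma$ is minimal, it follows that $\Gamma^\perp$, $\Gamma\cap\Gamma^\perp$ and $\Gamma+\Gamma^\perp$ lie in $\cL$. The last two have values of $\theta$ adding up to $2\theta(\Gamma)$, so both are minimal. Replacing $\Gamma$ by the intersection, we may assume $\Gamma\subseteq\Gamma^\perp$.

Put $J=\Gamma^\perp/\Gamma$. By minimality, every subchain $S$ of $J$ has $|S_2|\geq|S_0|$. If $|J_1|<|J_0|$, the last assertion of Lemma~\ref{le:pl} would produce a subchain violating this. So $|J_0|\leq|J_1|$, which says that
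\[
a-b\geq2\gamma_1-\gamma_0-\gamma_2.
\]
The space $\Gamma_1$ is totally isotropic and $M$ is definite. Thus $\Gamma_1$ injects into $Z$, and $\gamma_1\leq-b$. Proposition~\ref{pr:key} now gives
\[
a-b\geq(t+t^{-1}-2)(-\gamma_1)\geq(t+t^{-1}-2)b.\qedhere
\]
\end{proof}

\section{Expansion of subspaces}\label{se:exp}

The neighborhood of a family of subsets of $\{1,\ldots,m\}$ consists of all sets that differ from some member in at most one element. We recall Harper's theorem \cite{Ha} in the following form. Among families of a given size, the size of the neighborhood is minimized by a family which, for some $i$, contains all sets of size less than $i$ and none of size greater than $i$.

\begin{proof}[Proof of Proposition~\ref{pr:expand}]
A family of $i$-element sets has at least $\frac{m-i}{i+1}$ times as many supersets of size $i+1$ as it has members. A minimizer in Harper's theorem with at most $\binom m{k-1}$ members contains only sets of size at most $k-1$. So for every family with at most $\binom m{k-1}$ members, the neighborhood is larger by a factor of at least $\frac{m-k+1}k$.

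A Clifford module has the form $\Lambda(\xi_1,\ldots,\xi_m)\otimes U$, where the $f_i$ span the same space as the multiplications by $\xi_i$ and the contractions $\partial_i$. Order the basis vectors $\xi_I\otimes u_l$ first by $l$ and then by $\sum_{i\in I}2^i$. If $\xi_i$ or $\partial_i$ does not kill the leading term of a vector, then it takes that term to the leading term of the image. So for each $l$, the leading monomials of $VB$ include the neighborhood of those of $B$. A subspace has as many leading monomials as its dimension, and we sum over $l$.
\end{proof}

The next proof adapts Petridis's proof of Pl\"unnecke's inequality \cite{P}. See \cite{Le} for earlier linear versions of that argument.

\begin{proof}[Proof of Lemma~\ref{le:pl}]
Filter $VT$ by the spaces $\sum_{j\leq i}e_jT$. The successive quotients are the $T/T_i$, which gives the equality. For the inequality, filter $V^2T$ by the spaces $\sum_{j\leq i}e_jVT$. It suffices to show that $e_iVT_i\subseteq\sum_{j<i}e_jVT$.

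Let $x\in T_i$, and write $e_ix=\sum_{j<i}e_jx_j$ with $x_j\in T$. For $v\in V$, the defining relation of a chain gives
\[
e_ivx=\sum_{j<i}e_jvx_j+2h\Bigl(\langle v,e_i\rangle x-\sum_{j<i}\langle v,e_j\rangle x_j\Bigr).
\]
Since $h=e_0e_0$, the last term lies in $e_0VT$, and it vanishes if $i=0$. This proves the inequality. The final assertion follows because $|VT_i|\geq\tau|T_i|$.
\end{proof}

\section{Constructions}\label{se:con}

Suppose that $-1$ is a sum of squares in $F$. Then the Witt ring of $F$ is torsion \cite[Ch.~VIII]{La}, so we can fix a multiple $e$ of $4$ such that the sum of $e$ squares is a hyperbolic form. Let $4g$ be the least multiple of $e$ that is at least $r$.

Let $E$ have basis $\xi_1,\xi_1',\ldots,\xi_g,\xi_g'$, and let $\Lambda$ be its exterior algebra. Write $\eta\mapsto\bar\eta$ for the anti-automorphism fixing $E$, and $[\eta]$ for the coefficient of the top monomial. The hyperbolic space $E\oplus E^*$ acts on $\Lambda$ by multiplication and contraction, with $v^2=\langle v,v\rangle$. Each $v$ is self-adjoint for the perfect pairing $[\bar\eta\eta']$. By the choice of $g$, the form on $E\oplus E^*$ contains the sum of $r$ squares. Put
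\[
S_k=\Lambda^k\oplus\Lambda^{k-2}\oplus\cdots,\qquad\sigma_k=|S_k|=\sum_{i\leq k}\binom{2g-1}i,
\]
and define elements $\omega_i\in\Lambda^{2i}$ by
\[
\psi(x)=\prod_{i=1}^g(1+x\xi_i\xi_i')=\sum_i\omega_ix^i.
\]
Then $\overline{\psi(x)}\,\psi(y)=\psi(y-x)$.

We use Wilson's theorem on inclusion matrices \cite{Wi}. For $u\leq\min(w,v-w)$, the inclusion matrix of $u$-subsets against $w$-subsets of a $v$-set has rank over $F$ equal to
\[
\sum\left(\binom vi-\binom v{i-1}\right),
\]
where the sum is over those $0\leq i\leq u$ for which $\binom{w-i}{u-i}\neq0$ in $F$.

\begin{lemma}\label{le:wilson}
Let $1\leq k<g$, and let $\ell\geq1$ divide $\nu=g-k-1$. If $F$ has characteristic $p>0$, assume that $\ell$ is a power of $p$. Then the pairing $[\bar\eta\eta'\omega_\nu]$ on $\Lambda^{k+1}$ has corank at most $\zeta=\binom{2g}{k+1-2\ell}$.
\end{lemma}

\begin{proof}
We must bound the kernel of multiplication by $\omega_\nu$. Each monomial is a product of some pairs $\xi_i\xi_i'$ and some unpaired generators. Fix the unpaired generators, say $c$ of them. The corresponding block of the multiplication map is the inclusion matrix with $v=g-c$, $u=(k+1-c)/2$ and $w=u+\nu=v-u$.

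For $0\leq i<\ell$, the number $\binom{\nu+i}i$ is nonzero in $F$; in characteristic $p$ this is Lucas's theorem. So the block has kernel of dimension at most $\binom v{u-\ell}$. Summed over the blocks, these numbers count the monomials of degree $k+1-2\ell$.
\end{proof}

\begin{prop}\label{pr:con}
Let $k$ and $\zeta$ be as in Lemma~\ref{le:wilson}. Let $j>k+1$ and $N_0=2^{2g+1}j$. Then $F$ has a formula of type $[r,s_0,n_0]$ with
\[
s_0\geq N_0-2j(\sigma_{k+1}+\sigma_{k-1}+\zeta)-e,\qquad n_0\leq N_0-2(2j-k-1)\sigma_k+e.
\]
\end{prop}

\begin{proof}
Let $U_1=F[x]/(x^j)$ and $U_2=F[y]/((y-1)^j)$. Let $\mu\colon U_1\otimes U_2\to F$ take the coefficient of $x^{j-1}(y-1)^{j-1}$. Since $y-x$ is a unit, we can define a pairing
\[
\beta(u_1,u_2)=\mu\bigl((y-x)^{k-g}u_1u_2\bigr).
\]
Adding the two evaluation pairings extends $\beta$ to a perfect pairing between $P_1=U_1\oplus U_2^*$ and $P_2=U_2\oplus U_1^*$.

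Give $W=(\Lambda\otimes P_1)\oplus(\Lambda\otimes P_2)$ the symmetric form in which the two summands are totally isotropic and are paired by $[\bar\eta\eta']\beta(p_1,p_2)$. The even and odd parts of $W$ are orthogonal hyperbolic spaces of dimension $N_0$. Each $v\in E\oplus E^*$ is self-adjoint and exchanges them, so $\langle vw,vw\rangle=\langle v,v\rangle\langle w,w\rangle$. If $\eta$ and $\eta'$ are homogeneous with degrees adding up to $2i\leq2g$, then
\begin{equation}\label{eq:pair}
\langle\eta\psi(x)u_1,\eta'\psi(y)u_2\rangle=[\bar\eta\eta'\omega_{g-i}]\;\mu\bigl((y-x)^{k-i}u_1u_2\bigr).
\end{equation}

Let $U_1'\subseteq U_1$ consist of the polynomials of degree less than $j-k-1$. Define
\[
B=S_k\psi(x)U_1'\oplus S_k\psi(y)U_2,\qquad A=S_{k+1}\psi(x)U_1\oplus S_{k+1}\psi(y)U_2.
\]
As $\psi(x)$ and $\psi(y)$ are units, $|B|=(2j-k-1)\sigma_k$ and $|A|=2j\sigma_{k+1}$. A contraction $\partial$ satisfies $\partial\psi(x)=x(\partial\omega_1)\psi(x)$. Hence $vB\subseteq A$ for every $v$.

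The space $B$ is totally isotropic. Indeed, for elements of $B$ we have $i\leq k$ in \eqref{eq:pair}, and $(y-x)^{k-i}u_1$ has degree less than $j-1$ in $x$.

By contrast, the form on $A$ has large rank. Take $\eta,\eta'\in\Lambda^{k+1}$ in \eqref{eq:pair}. For $u_1$ of degree less than $j$, the coefficient of $x^{j-1}$ in $u_1(x)/(y-x)$ is $y^{-j}u_1(y)$. So the pairing $\mu(u_1u_2/(y-x))$ is perfect. By Lemma~\ref{le:wilson}, the form on $A$ has rank
\[
\rho\geq2j(\sigma_{k+1}-\sigma_{k-1}-\zeta).
\]

Take the orthogonal complements of $A$ and $B$ within their respective parity parts of $W$. Then $vA^\perp\subseteq B^\perp$. Let $Y$ be a complement to the radical of $A^\perp$, and let $Z=B^\perp/B$. We obtain a bilinear map $(E\oplus E^*)\times Y\to Z$ that multiplies the quadratic forms, where
\[
|Y|=N_0-2|A|+\rho\geq N_0-2j(\sigma_{k+1}+\sigma_{k-1}+\zeta),\qquad|Z|=N_0-2|B|.
\]

It remains to pass to sums of squares. The space $Z$ is hyperbolic. Let $R$ be the radical of $A$. Then $R^\perp/R\cong Y\perp A/R$ is hyperbolic. So is $A/R$, being spanned by two totally isotropic subspaces. Hence $Y$ is hyperbolic. A hyperbolic form of dimension $u$ contains a sum of at least $u-e$ squares, and is contained in a sum of at most $u+e$ squares.
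\end{proof}

Over formally real fields we use a standard restriction of Clifford multiplication.

\begin{lemma}\label{le:realcon}
Let $g=\lceil r/4\rceil$, $1\leq k<g$, $j\geq1$ and $N_0=2^{2g}j$. There is a formula of type $[r,N_0-2j\sigma_{k+1},N_0-2j\sigma_k]$ with integer coefficients.
\end{lemma}

\begin{proof}
Let $v\in\C^{2g}$ act on $\Lambda(\C^{2g})$ by exterior multiplication plus its Hermitian adjoint. This multiplies Hermitian norms, and it has integer coefficients in real and imaginary parts. It maps the degrees $k+3,k+5,\ldots$ into the degrees $k+2,k+4,\ldots$. Take the direct sum of $j$ copies of this restriction.
\end{proof}

In both constructions $N_0$ is a multiple of $\delta(r)$, since $2g\geq m+1$.

\section{Computations}\label{se:comp}

In this section $F$ is fixed and $r\to\infty$. Let $s\geq2^r$ and $n=r*_Fs$, with $N$ the next multiple of $\delta=\delta(r)$. Put $a=N-s$ and $b=N-n$.

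It is convenient to let $\kappa\in(0,\frac12)$ be any sequence for which $\delta^{H(\kappa)}$ and $\delta^{1-H(\kappa)}$ are superpolynomial in $r$, not necessarily the one defined by $a$. Put
\[
\lambda=\frac{1-\kappa}\kappa,\qquad\chi=\frac{(\lambda-1)^2}{2\lambda}=\frac{(1-2\kappa)^2}{2\kappa(1-\kappa)}.
\]

\begin{prop}\label{pr:asym}\mbox{}
\begin{enumerate}[(a)]
\item If $a\leq\delta^{H(\kappa)}$, then $a-b\geq(1-o(1))\chi b$. For formally real $F$ the right side may be doubled.
\item If $a\geq\delta^{H(\kappa)}$ and $F$ is not formally real, then $a-b\leq(1+o(1))\chi b$.
\item If $a\geq\delta^{H(\kappa)}$, then $a-b\leq(1+o(1))(\lambda-1)b$ for every $F$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $D=m\min(\kappa,\frac12-\kappa)$. Expanding $H$ at $0$ and at $\frac12$ shows that $D\log\lambda$ and $m\min(H(\kappa),1-H(\kappa))$ agree up to bounded factors. So $\lambda^D$ is superpolynomial. This forces $D\to\infty$, and in particular $\chi$ and $\lambda-1$ are eventually at least $r^{-2}$.

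Choose integers $\ell\to\infty$ with $\ell=o(D)$ such that $\lambda^\ell$ is still superpolynomial. In characteristic $p>0$, take $\ell$ to be a power of $p$. For $m'=m+O(1)$ and $i=\kappa m+O(\ell)$, the ratio $\lambda'=\binom{m'}{i+1}/\binom{m'}i$ satisfies
\begin{equation}\label{eq:ratio}
\lambda'\sim\lambda,\qquad\lambda'-1\sim\lambda-1,\qquad\log\lambda'\sim\log\lambda.
\end{equation}
By Stirling's formula, $\binom{m'}{\lfloor\kappa m\rfloor}$ and $\delta^{H(\kappa)}$ agree up to a factor polynomial in $r$.

For (a), take $k=\lfloor\kappa m\rfloor+\ell$. Then $\binom mk/a$ is superpolynomial, so Theorem~\ref{th:cond} applies. Its coefficient $(m-2k)^2/(2k(m-k))$ is asymptotic to $\chi$.

For (b), choose $k$ between $\kappa m-2\ell$ and $\kappa m-\ell$ with $\ell$ dividing $g-k-1$. Since $2g=m+O(1)$, both $a/\sigma_{k+1}$ and $\sigma_k/\zeta$ are superpolynomial. Bound $\sigma_k$ above by a geometric series, and below by its $\ell$ largest terms. With \eqref{eq:ratio} this gives
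\[
\sigma_k\sim\frac\lambda{\lambda-1}\binom{2g-1}k.
\]
Consequently
\begin{equation}\label{eq:diff}
\sigma_{k+1}-\sigma_k\sim(\lambda-1)\sigma_k,\qquad\sigma_{k+1}-2\sigma_k+\sigma_{k-1}\sim2\chi\sigma_k.
\end{equation}

Put $w=2(\sigma_{k+1}+\sigma_{k-1}+\zeta)$ and $j=\lfloor(a-e)/w\rfloor$. Then $j$ is superpolynomial. In Proposition~\ref{pr:con} we have $N_0=O(\delta^2/w)=o(2^r)$, so eventually $N_0\leq N$. Add to that formula a Hurwitz--Radon formula of type $[r,N-N_0,N-N_0]$, in new $y$ variables. The sum has at least $s$ variables $y$, and it shows that
\[
b\geq2(2j-k-1)\sigma_k-e.
\]
Since $a\leq(j+1)w+e$, it follows from \eqref{eq:diff} that
\[
\frac ab\leq\frac w{4\sigma_k}\bigl(1+O(r/j)\bigr)=1+(1+o(1))\chi.
\]

For (c), argue in the same way with Lemma~\ref{le:realcon} and $j=\lfloor a/(2\sigma_{k+1})\rfloor$. This gives $a/b\leq(1+1/j)\sigma_{k+1}/\sigma_k$, and \eqref{eq:diff} finishes the proof.
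\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:real}]
Along a regular sequence, apply Proposition~\ref{pr:asym} with $a=\delta^{H(\kappa)}$. This proves Theorem~\ref{th:real} and the second assertion of Theorem~\ref{th:main}.

For the first assertion it is enough to treat sequences along which the parameter $\kappa$ defined by $a$ converges. If the limit lies in $(0,\frac12)$, the sequence is regular, and
\[
\frac{n-s}{N-s}=\frac\chi{1+\chi}+o(1)=\frac{(1-2\kappa)^2}{\kappa^2+(1-\kappa)^2}+o(1).
\]
If the limit is $0$, apply Proposition~\ref{pr:asym}(a) with arbitrarily small constant parameters to see that $(n-s)/(N-s)\to1$. If the limit is $\frac12$, apply part (b) with constant parameters arbitrarily close to $\frac12$ to see that this ratio tends to $0$.
\end{proof}

\appendix

\section{Approximate Clifford modules}

Here we prove Proposition~\ref{pr:stable}. For a true group action, the fact that an almost invariant subspace is near an invariant one is known; see \cite{Wa,KP}. We need a version for approximate actions, and include a proof.

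\begin{lemma}\label{le:inv}
Let $G$ be a finite group. Let $\alpha_g$, for $g\in G$, be invertible operators on a vector space such that each $\alpha_g\alpha_h$ differs from $\alpha_{gh}$ or $-\alpha_{gh}$ by rank at most $\epsilon$. For a subspace $P$ put $e(P)=\max_g\dist(P,\alpha_gP)$. Then there is a subspace $P'$ with $e(P')\leq300\epsilon$ and $\dist(P,P')\leq6e(P)$.
\end{lemma}

\begin{proof}
Suppose that $E=e(P)>300\epsilon$. It suffices to find $Q$ with $e(Q)\leq E/2$ and $\dist(P,Q)\leq3E$, since we can then iterate. For integers $-20\leq i\leq20$ define
\[
c(Q)=\frac1{\#G}\sum_g\dist(Q,\alpha_gP),\qquad c_i(Q)=c(Q)+\frac i{40}(|Q|-|P|).
\]
Let $Q_i$ minimize $c_i$, with minimum value $\mu_i$. Since $c_i\geq c/2$ and $c_i(P)\leq E$, we have $0\leq\mu_i\leq E$ and $\dist(P,Q_i)\leq3E$.

The formula $\dist(Q,R)=2|Q+R|-|Q|-|R|$ shows that
\[
c(Q+Q')+c(Q\cap Q')\leq c(Q)+c(Q').
\]
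Reindexing the average gives $c(\alpha_hQ)\leq c(Q)+2\epsilon$. Take $Q=Q_i$ and $Q'=\alpha_hQ_i$, where $-20<i<20$. Then
\[
\mu_{i-1}+\mu_{i+1}\leq c_{i-1}(Q+Q')+c_{i+1}(Q\cap Q')\leq2\mu_i+2\epsilon-\tfrac1{40}\dist(Q,Q').
\]
Thus $e(Q_i)\leq40D_i+80\epsilon$, where $D_i=2\mu_i-\mu_{i-1}-\mu_{i+1}$. But
\[
\sum_{i=-19}^{19}(20-|i|)D_i=2\mu_0-\mu_{20}-\mu_{-20}\leq2E,
\]
and the weights add up to $400$. So some $D_i$ is at most $E/200$. For this $i$ we have $e(Q_i)\leq E/5+80\epsilon\leq E/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:stable}]
Let $\alpha_i$ equal $\sqrt{-1}\,f_i$ on $\ker(f_i^2+1)$, and the identity on a complement. The $\alpha_i$ are involutions that differ from $\sqrt{-1}\,f_i$ by rank at most $d$. They anticommute up to rank $5d$.

For $g\in G_m=(\mathbb Z/2)^{2m}$, let $\alpha_g$ be the corresponding ordered product. These operators satisfy the hypothesis of Lemma~\ref{le:inv} with $\epsilon=10m^2d$, and the signs are the same as for exactly anticommuting involutions. Let $G_k\subseteq G_m$ be given by the first $2k$ coordinates.

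A subspace $P\subseteq Y\oplus M$ identifies $\operatorname{pr}_Y(P)/(P\cap Y)$ with $\operatorname{pr}_M(P)/(P\cap M)$. Write $\rk P$ for their common dimension. It changes by at most $\dist(P,P')$ when $P$ is replaced by $P'$. We prove the following by induction on $k\leq m$, for an absolute constant $C_1$.

\smallskip
\emph{There are a space $M$ with $2k$ anticommuting involutions $\alpha_i$, and a subspace $P\subseteq Y\oplus M$, such that $e(P)\leq300\epsilon$ with respect to $G_k$ and $\rk P\geq|Y|-C_1k\epsilon$.}
\smallskip

For $k=0$ take $M=Y$ and the diagonal. Assume the statement for some $k<m$. On $Y$ put $\alpha=\alpha_{2k+1}$, $z=\sqrt{-1}\,\alpha_{2k+1}\alpha_{2k+2}$, and $Y_\pm=\ker(z\mp1)$. Then $Y_+\oplus Y_-$ has codimension at most $\epsilon$. Since $\alpha z\alpha=-z^{-1}$, the operator $\alpha$ exchanges $Y_+$ and $Y_-$.

Let $\pi$ be a projection with kernel $Y_+$ that fixes $Y_-$. It differs from $(1-z)/2$ by rank at most $\epsilon$. So it commutes with $\alpha_g$ up to rank $O(\epsilon)$ for every $g\in G_k$. It follows that the subspaces
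\[
P_+=P\cap(Y_+\oplus M),\qquad P_-=(\pi\oplus1)P
\]
have $e(P_\pm)=O(\epsilon)$. Applying rank--nullity for $\pi$ to $\operatorname{pr}_Y(P)$ and to $P\cap Y$ gives
\[
\rk P_++\rk P_-=\rk P.
\]
Intersecting $P_-$ with $Y_-\oplus M$ moves it by at most $\epsilon$. So for one choice of sign there is a subspace $Q\subseteq Y_\pm\oplus M$ with $e(Q)=O(\epsilon)$ and $2\rk Q\geq\rk P-2\epsilon$.

On $M'=M\oplus M$, let $\alpha_i$ act as $\operatorname{diag}(\alpha_i,-\alpha_i)$ for $i\leq2k$. Let $\alpha$ exchange the summands, and let $z$ act as $\pm\operatorname{diag}(1,-1)$, with the sign just chosen. This defines $2k+2$ anticommuting involutions. Identify $M$ with the first summand, and put
\[
P'=Q\oplus\alpha Q\subseteq Y\oplus M'.
\]
Then $\rk P'=2\rk Q$. The subspace $P'$ is invariant under $\alpha$ and $z$, so $e(P')=O(\epsilon)$ with respect to $G_{k+1}$. Lemma~\ref{le:inv} restores the bound $300\epsilon$, at a further cost of $O(\epsilon)$ in rank. None of these constants depends on $k$ or on $C_1$, so the induction is complete.

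Now take $k=m$. Both $P\cap M$ and $\operatorname{pr}_M(P)$ are moved by $O(\epsilon)$ under each $\alpha_g$. By Lemma~\ref{le:inv} for the exact action on $M$, they lie within $O(\epsilon)$ of submodules $M_0$ and $M_1$. After intersecting, we may assume $M_0\subseteq M_1$.

Replace $M$ by $M_1/M_0$, and $P$ by the image of $P\cap(Y\oplus M_1)$. We still have $e(P)=O(\epsilon)$. Both projections of $P$ now have kernel and cokernel of dimension $O(m\epsilon)$. Hence $P$ is within $O(m\epsilon)$ of the graph of a linear map $\phi\colon Y\to M$. The kernel and cokernel of $\phi$, and the images of the $\phi\alpha_i-\alpha_i\phi$, have dimension $O(m\epsilon)=O(m^3d)$. Finally, let $f_i$ act on $M$ as $\alpha_i/\sqrt{-1}$.
\end{proof}

\begin{thebibliography}{LMO}

\bibitem[A]{A} J. Adem, \emph{On the Hurwitz problem over an arbitrary field I, II}, Bol. Soc. Mat. Mexicana \textbf{25} (1980) and \textbf{26} (1981).

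\bibitem[DI1]{DI1} D. Dugger and D. C. Isaksen, \emph{The Hopf condition for bilinear forms over arbitrary fields}, Ann. of Math. \textbf{165} (2007).

\bibitem[DI2]{DI2} D. Dugger and D. C. Isaksen, \emph{Algebraic $K$-theory and sums-of-squares formulas}, Doc. Math. \textbf{10} (2005).

\bibitem[DI3]{DI3} D. Dugger and D. C. Isaksen, \emph{\'Etale homotopy and sums-of-squares formulas}, Math. Proc. Cambridge Philos. Soc. \textbf{145} (2008).

\bibitem[G]{G} S. Gaspers, \emph{A refutation of \#ETH via Ring CSPs, and its algorithmic consequences}, arXiv:2612.34699.

\bibitem[Ha]{Ha} L. H. Harper, \emph{Optimal numberings and isoperimetric problems on graphs}, J. Combin. Theory \textbf{1} (1966).

\bibitem[Hr]{Hr} P. Hrube\v s, \emph{A subquadratic upper bound on sum-of-squares composition formulas}, 39th Computational Complexity Conference, 2024.

\bibitem[HHZ]{HHZ} Y.-Q. Hu, H.-L. Huang, and C. Zhang, \emph{$\mathbb Z_2^n$-graded quasialgebras and the Hurwitz problem on compositions of quadratic forms}, Trans. Amer. Math. Soc. \textbf{370} (2018).

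\bibitem[KP]{KP} D. Kazhdan and A. Polishchuk, \emph{Almost invariant subspaces and operators}, preprint, 2021.

\bibitem[LY]{LY} K. Y. Lam and P. Yiu, \emph{Sums of squares formulae near the Hurwitz--Radon range}, The Lefschetz Centennial Conference, Part II, Contemp. Math. \textbf{58}, 1987.

\bibitem[La]{La} T. Y. Lam, \emph{Introduction to quadratic forms over fields}, Amer. Math. Soc., 2005.

\bibitem[Le]{Le} C. Lecouvey, \emph{Pl\"unnecke and Kneser type theorems for dimension estimates}, Combinatorica \textbf{34} (2014).

\bibitem[LMO]{LMO} A. Lenzhen, S. Morier-Genoud, and V. Ovsienko, \emph{New solutions to the Hurwitz problem on square identities}, arXiv:1007.2337.

\bibitem[Ly]{Ly} M. Lynn, \emph{Sums-of-squares formulas over algebraically closed fields}, arXiv:1510.05369.

\bibitem[P]{P} G. Petridis, \emph{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica \textbf{32} (2012).

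\bibitem[S]{S} D. B. Shapiro, \emph{Compositions of quadratic forms}, de Gruyter, 2000.

\bibitem[Wa]{Wa} F. O. Wagner, \emph{Almost invariant families}, Bull. London Math. Soc. \textbf{30} (1998).

\bibitem[Wi]{Wi} R. M. Wilson, \emph{A diagonal form for the incidence matrices of $t$-subsets vs.\ $k$-subsets}, European J. Combin. \textbf{11} (1990).

\bibitem[X]{X} H. Xie, \emph{An application of Hermitian $K$-theory: sums-of-squares formulas}, Doc. Math. \textbf{19} (2014).

\bibitem[ZZ]{ZZ} C. Zhang and H. Zhu, \emph{The Hurwitz sum-of-squares problem depends on the base field}, arXiv:2605.00590.

\end{thebibliography}

\end{document}
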